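# Noncommutative singular stochastic PDEs and the large $N$ limit of the matrix $\Phi^4_2$ dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dynamical $\Phi^4_2$ model with values in a tracial von Neumann algebra. We prove that it is globally well-posed on the plane when driven by a free or $q$-Gaussian white noise, and that the Langevin dynamics of the $N\times N$ Hermitian matrix model converges to the free equation. Both results hold at all times and for every coupling constant.

**Contents**

1. Introduction
2. Regular noise
3. Enhanced noises and products
4. Solving the equation
5. Large $N$ limit

A. Enhancing the matrix and $q$-Gaussian noises

## 1 – Introduction

Let $\xi$ be a spacetime white noise on a two-dimensional torus, with values in the $N\times N$ Hermitian matrices and normalized like the Gaussian unitary ensemble (GUE). Fix $\lambda>0$ and $m\in\mathbb R$. We are interested in the large $N$ behaviour of the equation
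$$(\partial_t-\Delta+m)\Phi=-\Phi^3+\sqrt{2\lambda}\,\xi. \tag{1.1}$$
This is the Langevin dynamics of the matrix field theory with action $\frac N\lambda\int\mathrm{Tr}\big(\frac12|\nabla\Phi|^2+\frac m2\Phi^2+\frac14\Phi^4\big)$, in which $\lambda$ is the 't Hooft coupling.

It is expected since 't Hooft's work [tH] that such theories have a limit as $N\to\infty$, described by a noncommutative *master field*. Greensite & Halpern [GH] proposed to obtain this field from a Langevin equation, and Douglas [Do] formulated their proposal as a nonlinear PDE driven by a free white noise. For finitely many matrices, free Langevin equations were studied by Biane & Speicher [BS] and Guionnet & Shlyakhtenko [GS]. In the continuum, the large $N$ limit is understood for the two-dimensional *vector* model, through the works of Shen, Smith, Zhu & Zhu [SSZZ] on the dynamics and Delgadino & Smith [DS] on the equilibrium. There the limit equation is linear once its law is given. For matrices it remains nonlinear.

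The closest work to ours is that of Chandra, Hairer & Peev [CHP]. They extend regularity structures to locally $m$-convex algebras, and solve the $\Phi^4$ equation on the three-dimensional torus *locally in time* for a $q$-Gaussian noise, with $q=0$ the free case. To our knowledge there is no global existence result for the free or $q$-Gaussian equation in any dimension where it is singular, and no proof that it describes the large $N$ limit of (1.1). We settle both questions in dimension two.

The solution of (1.1) is a distribution, so the equation has to be renormalized. Let $\Pi_j$ be the projection on the spatial frequencies $|k|\le 2^j$, and consider
$$(\partial_t-\Delta+m)\Phi_j=-\Phi_j^3+c_j(2+\Gamma)\Phi_j+\sqrt{2\lambda}\,\Pi_j\xi. \tag{1.2}$$
The constant $c_j$ diverges like $j$. For matrices $\Gamma u=\tau(u)1$, with $\tau=\frac1N\mathrm{Tr}$. Here is an informal version of what we prove.

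**1 – Theorem.** *Let $\lambda>0$ and $m\in\mathbb R$ be arbitrary.*

*(a) For $-1<q<1$, the renormalized equation (1.1) driven by a $q$-Gaussian white noise has a unique global solution, on a torus and on the plane.*

*(b) For the matrix equation, the normalized trace of any product of smeared fields, taken at arbitrary positive times, converges almost surely to its value for the free equation. Its fluctuations are $O(N^{-1+\eta})$ for every $\eta>0$. The size $L$ of the torus may be fixed, or tend to infinity with $\log L\le N$.*

*(c) From time $1$ on, these traces have moments that are bounded uniformly in $N$, in the volume, in time and in the initial condition.*

The precise statements are Theorems 10 and 11. The constants in (b) depend on the time horizon, and we do not prove that the equilibrium measures converge. Our solutions belong to all the noncommutative $L^p$ spaces, but we do not prove that they are bounded operators.

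*§1. One equation for all algebras.* Our strategy comes from Bailleul & Moench's work [BM] on mean field singular stochastic PDEs, which builds on [Ta, CDFM, BCD]. They regard a system of $n$ interacting fields as the limit equation itself, set on the finite probability space $\{1,\dots,n\}$. This is Tanaka's trick. The limit theorem then follows from the continuity of the solution in a noise that is enhanced by a term defined on two copies of the probability space.

We replace the probability space by a tracial von Neumann algebra $(\mathcal M,\tau)$, the finite space by $M_N(\mathbb C)$, and the two copies by the left and right actions of $\mathcal M$ on itself. The last step of [BM], a law of large numbers in Wasserstein distance, is not available here. Matrices do not approximate free semicircular families in the noncommutative Wasserstein distance [GJNS]. We use instead polynomial approximations of the solution that do not depend on the algebra.

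*§2. The enhanced noise.* As in Da Prato & Debussche [DPD], let $Z_j$ be the stationary solution of $(\partial_t-\Delta+1)Z_j=\sqrt{2\lambda}\,\Pi_j\xi$. The remainder $Y_j=\Phi_j-Z_j$ solves
$$\partial_tY=\Delta Y-Y^3-\mathsf F(\widehat Z,Y),\qquad \mathsf F(\widehat Z,u):=Zu^2+uZu+u^2Z+W(u)+R, \tag{1.3}$$
where $\widehat Z=(Z,W,R)$ is the triple $\widehat Z_j=(Z_j,W_j,R_j)$ given by
$$\begin{aligned}W_j(u)&:=Z_j^2u+Z_juZ_j+uZ_j^2-c_j(2+\Gamma)u+mu,\\ R_j&:=Z_j^3-c_j(2+\Gamma)Z_j+(m-1)Z_j.\end{aligned} \tag{1.4}$$

The two-sided term $Z_juZ_j-c_j\Gamma u$ cannot be controlled in operator norm uniformly in $N$ and $j$. Indeed, fix a torus, a time and a unit vector $v$, and let $u$ project on the span of the vectors $Z_j(x)v$. For large $N$ the $(v,v)$ coefficient of that term is close to $c_j$ at every $x$, so averaging in space does not help.

This term does converge as a distribution with values in the operators on $L^2(\mathcal M)$. Song, Weber & Wulkenhaar [SWW] used that point of view for the $\Phi^4$ model on the Moyal plane. By interpolation we find that it also acts on every $L^p(\mathcal M)$, $2\le p<\infty$, with a norm that is polynomial in $p$.

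*§3. Uniqueness.* The intersection of the $L^p$ spaces is not an $m$-convex algebra, and Picard iteration does not close in it. We first prove a priori bounds that are polynomial in $p$, in the spirit of [MW, TW, GuH]. We then compare two solutions in $L^2$. The monotonicity of the cube makes the low frequencies of the noise cost only a power of $\log p$. Taking $p$ of order $|\log\varepsilon|$, where $\varepsilon$ is the distance between the data, gives uniqueness and stability. This last device is Yudovich's [Yu].

**Organization of this work.** Section 2 treats the equation with a cut-off. Section 3 introduces the enhanced noises and the notion of solution. The deterministic theory and item (a) of Theorem 1 are in Section 4, and items (b) and (c) are proved in Section 5. The estimates on the white noises are postponed to Appendix A.

**Notations.**

– $(\mathcal M,\tau)$ is a von Neumann algebra with separable predual and a faithful normal tracial state. Hölder's inequality and the Riesz–Thorin theorem hold in the spaces $L^p(\mathcal M)$ [PX]. The operator norm is $\|\cdot\|_\infty$. All fields are self-adjoint, and fields on a torus are viewed as periodic fields on $\mathbb R^2$.

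– Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and let $\rho$ be the probability density on $\mathbb R^2$ proportional to $\langle x\rangle^{-3}$. Then $|\nabla\rho|+|\Delta\rho|\le C\rho$ and $\rho(x+h)\le C\langle h\rangle^3\rho(x)$. We set
$$\mathbb L^p:=L^p\big(\rho\,dx;L^p(\mathcal M)\big),\qquad\langle u,v\rangle:=\int\tau(uv)\,\rho\,dx.$$
The norm $\|\cdot\|_p$ of $\mathbb L^p$ is nondecreasing in $p$. We write $p'$ for the conjugate exponent and $\mathbb H^1:=\{u\in\mathbb L^2:\nabla u\in\mathbb L^2\}$.

– With $\delta_hu:=u(\cdot+h)-u$ and $0<s\le1$, we set
$$|u|_{s,p}:=\|u\|_p+\sup_{0<|h|\le1}|h|^{-s}\|\delta_hu\|_p.$$
Telescoping and Hölder's inequality give, with $C$ independent of $k$,
$$|u_1\cdots u_k|_{s,r}\le C\prod_l|u_l|_{s,p_l},\qquad \frac1r=\sum_l\frac1{p_l}\le1. \tag{1.5}$$

– $(\Delta_i)_{i\ge0}$ are smooth Littlewood–Paley blocks. Their symbols $\varphi_i$ are supported in $\{|k|\le2\}$ for $i=0$ and in $\{2^{i-1}\le|k|\le2^{i+1}\}$ for $i\ge1$. The heat semigroup is $P_t$. The space $C_b^2$ consists of the functions whose derivatives of order at most two are bounded and uniformly continuous.

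– A finite time horizon $T$ is fixed. Unless stated otherwise, the constants $C$ and $b$ in Sections 2.1, 3.1, 4.1 and 4.2 are absolute. In particular they depend neither on $\mathcal M$ nor on $p$.

## 2 – Regular noise

### 2.1 – The equation with a regular noise.

Let $E$ be the Banach space of triples $(Z,W,R)$, where $Z,R\in\mathcal M$ are self-adjoint and $W$ is a linear map that preserves self-adjointness and is bounded on $\mathcal M$ and on $L^2(\mathcal M)$. A ***regular noise*** is an element $\widehat Z$ of $C([0,T];C_b^2(\mathbb R^2;E))$. For $2\le p\le\infty$ we set
$$[\widehat Z]_p:=\sup_{t,x}\big(\|Z\|_\infty+\|W\|_{L^p\to L^p}+\|R\|_\infty\big).$$
Hölder's inequality gives
$$|\langle\phi,\mathsf F(\widehat Z,u)\rangle|\le3[\widehat Z]_p\,\|\phi\|_{\frac{p+1}{p-1}}\big(1\vee\|u\|_{p+1}\big)^2. \tag{2.1}$$
For even $p$ the function $v\mapsto\tau(v^p)$ is convex on self-adjoint elements, so $p\,\tau(u^{p-1}\Delta u)\le\Delta\tau(u^p)$. Integrating by parts, we get
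$$\langle u^{p-1},\Delta u\rangle\le C\|u\|_p^p,\qquad\langle u,\Delta u\rangle\le-\tfrac12\|\nabla u\|_2^2+C\|u\|_2^2. \tag{2.2}$$

**2 – Proposition.** *Let $\widehat Z$ be a regular noise and $y\in C_b^2(\mathbb R^2;\mathcal M)$. Equation (1.3) has a unique solution $Y\in C([0,T];C_b^2)$ with $Y_0=y$, and*
$$\|Y_t\|_\infty\le\|y\|_\infty\vee K,\qquad K:=C\big(1+[\widehat Z]_2+[\widehat Z]_\infty\big).$$

***Proof –*** The nonlinearity is locally Lipschitz on $C_b^2$, so Picard iteration gives a unique maximal solution. Differentiating the equation in space and using Gronwall's lemma shows that it persists as long as $\|Y_t\|_\infty$ is bounded.

Let $p$ be even and $v=\|Y_t\|_{p+2}\ge\|Y_t\|_p$. By (2.1), (2.2) and the Riesz–Thorin theorem,
$$\frac1p\frac d{dt}\|Y_t\|_p^p\le-v^{p+2}+K(1\vee v)^{p+1}.$$
So $\|Y_t\|_p$ decreases whenever it exceeds $K$. Now let $p\to\infty$. ▶

### 2.2 – Large $N$ limit with a fixed cut-off.

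For $1\le L\le\infty$ set $\mathbb T_L^2=(\mathbb R/2\pi L\mathbb Z)^2$, with $\mathbb T^2_\infty=\mathbb R^2$. Let $(e_k)$ be an orthonormal basis of $\mathfrak h=L^2(\mathbb R\times\mathbb T_L^2;\mathbb R)$. A white noise is a linear map $\xi$ from $\mathfrak h$ to the self-adjoint elements of $\mathcal M$, and we write $\xi_k=\xi(e_k)$. We consider three settings.

**(M)** $\mathcal M=M_N(\mathbb C)$ and $\log L\le N$. The $\xi_k$ are independent GUE matrices with $\mathbb E\,\tau(\xi_k^2)=1$, and $\Gamma u=\tau(u)1$.

**(Q)** $-1<q<1$, and $\mathcal M$ is generated by the $q$-Gaussians $\xi(h)=\ell(h)+\ell(h)^*$, where $\ell(h)$ is the left creation operator on the $q$-Fock space over $\mathfrak h$. This space is $L^2(\mathcal M)$. The map $\Gamma$ multiplies the $n$-th chaos by $q^n$, and is a contraction of $\mathcal M$ and of $L^2(\mathcal M)$ [BKS].

**(F)** $\mathcal M$ is generated by the values of a function $y\in C_b^2(\mathbb R^2;\mathcal M)$ and by a free semicircular family $(\xi_k)$ that is free from them, and $\Gamma u=\tau(u)1$. We are given deterministic functions $y^N\in C_b^2(\mathbb R^2;M_N(\mathbb C))$ with $\sup_N\|y^N\|_\infty<\infty$ and
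$$\tau\big(y^N(x_1)\cdots y^N(x_k)\big)\longrightarrow\tau\big(y(x_1)\cdots y(x_k)\big)\qquad\text{for all }x_1,\dots,x_k.$$
When $y$ is scalar, this is (Q) with $q=0$.

In each setting $Z_j(t,x)=\xi(g_j(t,x))$, for some $g_j(t,x)\in\mathfrak h$ with
$$\big(g_j(t,x),g_{j'}(t',x')\big)_{\mathfrak h}=\lambda\int_{|k|\le2^{j\wedge j'}}\frac{e^{-|t-t'|(1+|k|^2)}\,e^{ik\cdot(x-x')}}{1+|k|^2}\,\sigma_L(dk). \tag{2.3}$$
Here $\sigma_L$ is $(2\pi L)^{-2}$ times the counting measure of $L^{-1}\mathbb Z^2$, and $\sigma_\infty=(2\pi)^{-2}dk$. We take $c_j:=\|g_j\|_{\mathfrak h}^2$. The triple $\widehat Z_j$ of (1.4) is a regular noise, so Proposition 2 defines $\Phi_j=Z_j+Y_j$.

A superscript $N$ will refer to setting (M) with initial remainder $y^N$ and period parameter $L_N$, and a superscript $\infty$ to setting (F) with initial remainder $y$ and parameter $L$. We always assume that either $L_N=L<\infty$, or $L_N\to L=\infty$.

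Fix times $t_1,\dots,t_k\in(0,T]$ and real functions $f_1,\dots,f_k\in C_c^\infty(\mathbb R^2)$. Write $\Phi_t(f)=\int\Phi(t,x)f(x)\,dx$ and define the observable
$$O(\Phi):=\tau\big(\Phi_{t_1}(f_1)\cdots\Phi_{t_k}(f_k)\big).$$

The next proof borrows one fact from Theorem 6. For fixed $j$ there is a constant $K$ such that $\|Z_j^\infty\|_\infty\le K$ on $[0,T]\times\mathbb R^2$, and such that the same bound holds for $Z_j^N$ on events $\Omega_N$ whose probability tends to $1$.

**3 – Proposition.** *For fixed $j$, the variable $O(\Phi_j^N)$ converges in probability to $O(\Phi_j^\infty)$.*

***Proof –*** We work on $\Omega_N$, with constants that are uniform in $N\le\infty$. By Proposition 2 we have $\|\Phi_j\|_\infty\le K'$. Set $\chi(v)=(-K')\vee v\wedge K'$. Then $Y_j$ is a fixed point of
$$\Psi_\chi(u)_t:=P_ty+\int_0^tP_{t-s}\Big(Z_j-\chi(Z_j+u)^3+\big(c_j(2+\Gamma)-m\big)\chi(Z_j+u)\Big)_s\,ds.$$
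This map takes its values in a fixed ball for the operator norm. A Lipschitz function on $\mathbb R$ acts on self-adjoint elements as an $L^2(\mathcal M)$-Lipschitz map, with the same constant. So $\Psi_\chi^{\circ n}(0)$ converges to $Y_j$ in $L^2(\mathcal M)$, uniformly in $(t,x)$ and in $N$.

Let $\varepsilon>0$. Choose $n$ large, and then a polynomial $\widetilde\chi$ that is close to $\chi$ on a large interval. The iterate $\widetilde Y=\Psi_{\widetilde\chi}^{\circ n}(0)$ stays in a fixed ball for the operator norm and is close to $Y_j$ in $L^2(\mathcal M)$. We thus obtain $|O(\Phi_j)-O(Z_j+\widetilde Y)|\le\varepsilon$ for all $N\le\infty$.

The quantity $O(Z_j+\widetilde Y)$ is a finite sum of integrals, against finite measures that do not depend on $N$, of a power of $c_j$ times a product of traces of words in the values of $Z_j$ and $y$. The covariance (2.3) converges as $N\to\infty$. By Voiculescu's asymptotic freeness theorem [AGZ, Theorem 5.4.5], the trace of any word in independent GUE matrices and in the $y^N(x)$ converges in probability to its value in (F). The integrands are bounded on $\Omega_N$, so dominated convergence concludes the proof. ▶

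## 3 – Enhanced noises and products

### 3.1 – The space of enhanced noises.

We say that a regular noise has ***size at most*** $A\ge1$ if
$$[\Delta_i\widehat Z]_p\le A(p+i)^{15}\qquad(i\ge0,\ 2\le p<\infty). \tag{3.1}$$
The value $15$ plays no particular role. The space $\mathcal N_T(A)$ of ***enhanced noises*** is the completion of the set of these regular noises for the distance
$$\mathsf d(\widehat Z,\widehat Z'):=\sup_{i\ge0}2^{-i/6}\big[\Delta_i(\widehat Z-\widehat Z')\big]_2.$$
Its elements are triples of time-dependent distributions that satisfy (3.1) for $p=2$. We will often use the elementary bound
$$\sum_{i>J}(p+i)^{15}2^{-is}\le Cs^{-16}2^{-Js/2}\qquad(0<s\le1/p,\ J\ge-1). \tag{3.2}$$

**4 – Lemma.** *For $i\ge0$, $0<s\le1$ and $2\le p<\infty$, one has*
$$\begin{aligned}|\langle\Delta_iZ,u\rangle|+|\langle\Delta_iR,u\rangle|&\le C2^{-is}[\Delta_i\widehat Z]_p\,|u|_{s,1},\\ |\langle\phi,(\Delta_iW)u\rangle|&\le C2^{-is}[\Delta_i\widehat Z]_p\,|\phi|_{s,p'}\,|u|_{s,p},\\ |\langle\phi,\mathsf F(\Delta_i\widehat Z,u)\rangle|&\le C2^{-is}[\Delta_i\widehat Z]_p\,|\phi|_{s,\frac{p+1}{p-1}}\big(1\vee|u|_{s,p+1}\big)^2.\end{aligned}$$

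***Proof –*** For $i=0$ this is Hölder's inequality. For $i\ge1$ set $V=\Delta_iW$. Then $V=K_i*V$, where $K_i=4^iK(2^i\cdot)$ for a fixed Schwartz function $K$ with integral zero. Hence
$$\langle\phi,Vu\rangle=\int K_i(h)\big(I(h)-I(0)\big)\,dh,\qquad I(h):=\int\tau\big(\phi(x+h)\,V(x)u(x+h)\big)\rho(x+h)\,dx.$$
We have $|I(h)-I(0)|\le C|h|^s[\Delta_i\widehat Z]_p|\phi|_{s,p'}|u|_{s,p}$. For $|h|\le1$ this follows by changing $\phi$, $u$ and $\rho$ one at a time. For $|h|>1$ it suffices to apply Hölder's inequality to each term. This gives the second bound, and the first is proved in the same way.

The third bound follows from the first two, from (1.5) and from the identity
$$\langle\phi,Zu^2+uZu+u^2Z\rangle=\langle Z,u^2\phi+u\phi u+\phi u^2\rangle.\qquad ▶$$

For even $p\ge2$ we set
$$\mathcal E_p(u):=1+\|\nabla u\|_2^2+\|u\|_{p+2}^{p+2},\qquad\theta_p:=\frac2{p(p+1)},\qquad\mathcal D(u):=\|u\|_2^2+\|\nabla u\|_2^2+\|u\|_4^4.$$
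For $|h|\le1$ we have $\|\delta_hu\|_2\le C|h|\|\nabla u\|_2$ and $\|\delta_hu\|_{p+2}\le C\|u\|_{p+2}$. Since $\frac1{p+1}=\frac{\theta_p}2+\frac{1-\theta_p}{p+2}$, Hölder's inequality yields
$$1\vee|u|_{\theta_p,p+1}\le C\,\mathcal E_p(u)^{\frac1{p+1}}. \tag{3.3}$$
The same reasoning gives
$$|u|_{\frac13,2}^2\le C\|u\|_2^{4/3}\mathcal D(u)^{1/3},\qquad|u|_{\frac13,3}^3\le C\mathcal D(u),\qquad|u|_{\frac13,\frac{2p}{p-1}}^2\le C\mathcal D(u)^{1-\frac1p}. \tag{3.4}$$
The last bound holds for all real $p\ge3$. It follows from the first two, because $|u|_{\frac13,\frac{2p}{p-1}}\le|u|_{\frac13,2}^{1-3/p}|u|_{\frac13,3}^{3/p}$.

Set $\mathcal V:=L^2(0,T;\mathbb H^1)\cap L^4(0,T;\mathbb L^4)$. By (3.4) and Lemma 4 with $p=2$ and $s=1/3$, the formula
$$\mathsf F(\widehat Z,Y):=\sum_i\mathsf F(\Delta_i\widehat Z,Y)$$
defines an element of the dual $\mathcal V'$. It depends continuously on $(\widehat Z,Y)\in\mathcal N_T(A)\times\mathcal V$, since the bounds are multilinear.

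**5 – Definition.** *Let $\widehat Z\in\mathcal N_T(A)$, $y\in\mathbb L^2$ and $g\in L^2(0,T;\mathbb L^2)$. A **solution with data** $(\widehat Z,y,g)$ is a function $Y\in\mathcal V\cap C([0,T];\mathbb L^2)$ such that $Y_0=y$ and*
$$\partial_tY=\Delta Y-Y^3-\mathsf F(\widehat Z,Y)+g\quad\text{in }\mathcal V'.$$

We omit $g$ when it vanishes. Recall that if $D\in\mathcal V$ and $\partial_tD\in\mathcal V'$, then $\|D_t\|_2^2$ is absolutely continuous with derivative $2\langle D,\partial_tD\rangle$. This is Lions' lemma [Li], which is proved by mollifying in time.

### 3.2 – Enhancement of the white noises.

The next statement is proved in Appendix A.

**6 – Theorem.** *In each of the settings (M), (Q) and (F) there is $A\ge1$ such that every $\widehat Z_j$ has size at most $A$, and*
$$\mathsf d(\widehat Z_j,\widehat Z_{j'})\le A\,2^{-j/7}\qquad(j'\ge j).$$
*So $\widehat Z_j$ converges to some $\widehat Z\in\mathcal N_T(A)$. In (Q) and (F) the number $A$ depends only on $\lambda$, $m$ and $q$. In (M) it is random, and*
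$$\|A\|_{L^r(\Omega)}\le C(r/N)^3\qquad(r\ge N),$$
*where $C$ depends only on $\lambda$, $m$ and $T$.*

Markov's inequality with $r=N$ shows that, in setting (M), there is a constant $A_0$ such that
$$\mathbb P(A>A_0)\le e^{-N},\qquad\text{and}\qquad\sup_{N,L}\mathbb E[A^r]<\infty\quad\text{for every }r. \tag{3.5}$$
The events $\Omega_N$ of Section 2.2 are the events $\{A\le A_0\}$.

## 4 – Solving the equation

### 4.1 – A priori bounds.

**7 – Proposition.** *Let $\widehat Z$ be a regular noise of size at most $A$, and let $y\in C_b^2$. The solution of (1.3) satisfies*
$$\sup_{t\le T}\|Y_t\|_2^2+\int_0^T\mathcal D(Y_t)\,dt\le C\|y\|_2^2+T(CA)^b \tag{4.1}$$
*and*
$$|Y_t|_{\frac13,p}\le\Big(\frac{CAp}{t\wedge1}\Big)^b\qquad(0<t\le T,\ 2\le p<\infty). \tag{4.2}$$

***Proof –*** *Step 1: Integrability.* Fix an even $p\ge2$. Set $U_p=\frac12\|Y\|_2^2+\frac1p\|Y\|_p^p$ and $\mathcal E=\mathcal E_p(Y)$. From (2.2),
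$$\dot U_p+\tfrac12\mathcal E\le C\mathcal E^{\frac p{p+2}}+\sum_i\big|\big\langle Y+Y^{p-1},\mathsf F(\Delta_i\widehat Z,Y)\big\rangle\big|.$$
We bound the $i$-th term in two ways. In both we use the exponent $2$ for the test function $Y$ and the exponent $p$ for $Y^{p-1}$.

- By (2.1), it is at most $6A(p+i)^{15}\mathcal E^{\frac{p+1}{p+2}}$.
- By Lemma 4 with $s=\theta_p$, together with (1.5) and (3.3), it is at most $C^pA(p+i)^{15}2^{-i\theta_p}\mathcal E$.

Take $J=\lceil C_1Ap^3\rceil$, with $C_1$ a large absolute constant. By (3.2) and the second bound, the terms $i>J$ add up to at most $\mathcal E/8$. By the first bound, the other terms on the right-hand side add up to at most $\frac18K_p\,\mathcal E^{\frac{p+1}{p+2}}$, with $K_p\le(CAp)^b$. This is at most $\frac18\mathcal E+K_p^{p+2}$, so
$$\dot U_p+\tfrac14\mathcal E_p(Y)\le K_p^{p+2}. \tag{4.3}$$
The case $p=2$ gives (4.1).

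In general $U_p^{1+2/p}\le\mathcal E$. Hence $\frac d{dt}U_p^{-2/p}\ge\frac1{4p}$ whenever $U_p^{1/p}\ge2K_p$. It follows that
$$\|Y_t\|_p\le2U_p(t)^{1/p}\le4K_p+4\sqrt{p/t}. \tag{4.4}$$

*Step 2: Regularity.* It suffices to treat integer $p\ge2$. Set $n=4p$ and $\delta=\frac12(t\wedge1)$. By (4.3) and (4.4),
$$\int_{t-\delta}^t\mathcal E_n(Y_s)\,ds\le(CAn/\delta)^{b(n+2)}. \tag{4.5}$$

Let $|h|\le1$ and $\|\phi\|_{p'}\le1$. Let $k_s$ be the heat kernel at time $s$ translated by $h$, minus the heat kernel. Define $\psi_s$ by $\rho\psi_s=k_s*(\rho\phi)$, so that $\langle\phi,\delta_hP_su\rangle=\langle\psi_s,u\rangle$. For $s\le1$ we have
$$\int\langle x\rangle^3\big(|k_s|+|\nabla k_s|\big)\,dx\le C|h|^{1/3}s^{-2/3}.$$
Minkowski's inequality and the properties of $\rho$ then give
$$|\psi_s|_{\theta_n,p'}\le C\big(\|\psi_s\|_{p'}+\|\nabla\psi_s\|_{p'}\big)\le C|h|^{1/3}s^{-2/3}.$$

Write Duhamel's formula on $[t-\delta,t]$. Since $\frac{n+1}{n-1}\le p'$, we may apply Lemma 4 with exponent $n$ and regularity $\theta_n$. With (3.2) and (3.3) we obtain
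$$\frac{|\langle\phi,\delta_hY_t\rangle|}{C|h|^{1/3}}\le\frac{\|Y_{t-\delta}\|_p}{\delta^{2/3}}+\int_{t-\delta}^t\frac{\|Y_s\|_{3p}^3+A\theta_n^{-16}\,\mathcal E_n(Y_s)^{\frac2{n+1}}}{(t-s)^{2/3}}\,ds.$$
The exponent conjugate to $\frac{n+1}2$ is at most $\frac97$, and $\frac23\cdot\frac97<1$. So Hölder's inequality in time, (4.4) and (4.5) bound the right-hand side by $(CAp/\delta)^b$, for a larger $b$. Taking the supremum over $\phi$ and $h$ gives (4.2). ▶

### 4.2 – Stability.

Only one of the two solutions below is required to satisfy the a priori bounds.

**8 – Proposition.** *Let $\widehat Z,\widehat Z'\in\mathcal N_T(A)$. Let $Y$ be a solution with data $(\widehat Z,y,g)$, and let $Y'$ be a solution with data $(\widehat Z',y')$ that satisfies (4.1) and (4.2). Assume that, for some $0<\varepsilon\le1$,*
$$\|y-y'\|_2+\mathsf d(\widehat Z,\widehat Z')^{3/4}+\|g\|_{L^2(0,T;\mathbb L^2)}\le\varepsilon.$$
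*Then for every $\eta\in(0,1)$*
$$\sup_{t\le T}\|Y_t-Y_t'\|_2^2+\int_0^T\mathcal D(Y_t-Y_t')\,dt\le C_*\,\varepsilon^{2-2\eta}, \tag{4.6}$$
*where $C_*$ depends only on $A$, $T$, $\eta$ and an upper bound for $\|y'\|_2$.*

***Proof –*** Set $D=Y-Y'$, $M=Y'+D/2$ and $\mathcal D=\mathcal D(D)$. The bilinear form
$$H(u,v):=\langle u,\,vD^2+DvD+D^2v\rangle$$
is symmetric. We have $H(u,u)=2\|uD\|_2^2+\langle uD,uD\rangle$, and the last term has modulus at most $\|uD\|_2^2$. Therefore
$$0\le H(u,u)\le3\|u\|_\infty^2\|D\|_2^2. \tag{4.7}$$
Expanding around $M$ and using the trace property, we find
$$\begin{aligned}\langle D,Y^3-Y'^3\rangle&=H(M,M)+\tfrac14\|D\|_4^4,\\ \langle D,\mathsf F(\widehat Z,Y)-\mathsf F(\widehat Z,Y')\rangle&=2H(Z,M)+\langle D,WD\rangle.\end{aligned}$$
With (2.2), this gives for almost every $t$
$$\begin{aligned}\frac12\frac d{dt}\|D\|_2^2+\frac14\mathcal D\le{}&C\|D\|_2^2+\|g\|_2^2-H(M,M)-2H(Z,M)\\&-\langle D,WD\rangle-\langle D,\mathsf F(\widehat Z-\widehat Z',Y')\rangle.\end{aligned}$$

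*Step 1: The last two terms.* Write $\mathsf d=\mathsf d(\widehat Z,\widehat Z')$. By Lemma 4, (3.4) and Young's inequality,
$$|\langle D,WD\rangle|\le CA|D|_{\frac13,2}^2\le\tfrac1{32}\mathcal D+CA^2\|D\|_2^2$$
and
$$|\langle D,\mathsf F(\widehat Z-\widehat Z',Y')\rangle|\le C\mathsf d\,|D|_{\frac13,3}\big(1\vee|Y'|_{\frac13,3}\big)^2\le\tfrac1{32}\mathcal D+C\mathsf d^{3/2}\big(1+\mathcal D(Y')\big).$$

*Step 2: Low frequencies of $Z$.* For an integer $J$ to be chosen, write $Z=Z^{\le}+Z^{>}$ with $Z^{\le}=\sum_{i\le J}\Delta_iZ$. Completing the square and using (4.7) and (3.1), we get
$$H(M,M)+2H(Z^{\le},M)\ge-H(Z^{\le},Z^{\le})\ge-3A^2(2+J)^{32}\|D\|_2^2.$$

*Step 3: High frequencies of $Z$.* Set $p:=3+\log(1/\varepsilon)$. We have $2H(Z^>,M)=3\langle Z^>,D^3\rangle+2H(Z^>,Y')$. By Lemma 4, (1.5), (3.2) and (3.4),
$$\begin{aligned}2|H(Z^>,M)|&\le CA\,2^{-J/6}\Big(|D|_{\frac13,3}^3+|Y'|_{\frac13,p}\,|D|_{\frac13,\frac{2p}{p-1}}^2\Big)\\&\le CA\,2^{-J/6}\Big(\mathcal D+|Y'|_{\frac13,p}\,\mathcal D^{1-\frac1p}\Big).\end{aligned}$$
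Young's inequality and the choice of $p$ give
$$\mathcal D^{1-\frac1p}\le\varepsilon^{-2/p}(\mathcal D+\varepsilon^2)\le e^2(\mathcal D+\varepsilon^2).$$
At each time $t$ we now take
$$J=J(t):=\Big\lceil C_2\log\frac{Ap}{t\wedge1}\Big\rceil,$$
with $C_2$ a large absolute constant. Since $Y'$ satisfies (4.2), we get $2|H(Z^>,M)|\le\frac1{32}(\mathcal D+\varepsilon^2)$.

*Step 4: Conclusion.* Collecting these bounds and using $\mathsf d^{3/2}\le\varepsilon^2$, we obtain
$$\frac d{dt}\|D\|_2^2+\frac14\mathcal D\le CA^2\big(2+J(t)\big)^{32}\|D\|_2^2+2\|g\|_2^2+C\varepsilon^2\big(1+\mathcal D(Y')\big).$$
The time integral of $(2+J(t))^{32}$ is at most a constant, depending on $A$ and $T$, times $(\log p)^{32}$. By Gronwall's lemma and (4.1), the left-hand side of (4.6) is at most
$$C_*\,\varepsilon^2\exp\Big(C_*\big(\log(3+|\log\varepsilon|)\big)^{32}\Big).$$
The exponential is $O(\varepsilon^{-2\eta})$ for every $\eta>0$. ▶

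### 4.3 – Global well-posedness.

**9 – Theorem.** *For every $(\mathcal M,\tau)$, every $\widehat Z\in\mathcal N_T(A)$ and every $y\in\mathbb L^2$, there is a unique solution with data $(\widehat Z,y)$. It satisfies (4.1) and (4.2), so any two such solutions satisfy (4.6).*

***Proof –*** Approximate $\widehat Z$ by regular noises of size at most $A$, and approximate $y$ in $\mathbb L^2$ by elements of $C_b^2$. By Propositions 2, 7 and 8, the corresponding solutions form a Cauchy sequence in $\mathcal V\cap C([0,T];\mathbb L^2)$. The limit $Y'$ is a solution, because each term of the equation is continuous with values in $\mathcal V'$. It satisfies (4.1) and (4.2) by lower semicontinuity of the norms.

If $Y$ is any solution with the same data, Proposition 8 applies to the pair $(Y,Y')$ for every $\varepsilon>0$. Hence $Y=Y'$. ▶

The next statement is item (a) of Theorem 1.

**10 – Theorem.** *Consider any of the settings (M), (Q) and (F), with $\lambda>0$, $m\in\mathbb R$ and $y\in\mathbb L^2$. There is a unique function $Y$ on $[0,\infty)$ that is, on each interval $[0,T]$, a solution with data $(\widehat Z,y)$, where $\widehat Z$ is the enhanced noise of Theorem 6. The solutions $Y_j$ with data $(\widehat Z_j,y)$ satisfy*
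$$\sup_{t\le T}\|Y_t-Y_{j,t}\|_2\le C\,2^{-j/20}, \tag{4.8}$$
*where $C$ depends only on $A$, $T$ and a bound for $\|y\|_2$. In settings (Q) and (F) one has moreover $\sup_{t\ge1}|Y_t|_{\frac13,p}\le(Cp)^b$ for all $2\le p<\infty$, independently of $y$.*

***Proof –*** Combine Theorems 6 and 9. For large $j$, the bound (4.8) is (4.6) with $\eta=1/2$ and $\varepsilon=(A2^{-j/7})^{3/4}$. For the other values of $j$ it follows from (4.1). The last claim is (4.2), since $A$ does not depend on $T$ in these settings. ▶

We call $\Phi:=Z+Y$ the solution of (1.1). It is the limit of the solutions of the renormalized equations (1.2). If $L<\infty$ and $y$ is periodic, uniqueness shows that $\Phi$ is periodic, so it solves the equation on the torus.

## 5 – Large $N$ limit

We keep the assumptions and notations of Section 2.2. The next statement gives items (b) and (c) of Theorem 1.

**11 – Theorem.** *Let $\lambda>0$ and $m\in\mathbb R$, and let $O$ be any observable as in Section 2.2.*

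*(i) $O(\Phi^N)$ converges to $O(\Phi^\infty)$ almost surely and in every $L^r(\Omega)$, $r<\infty$.*

*(ii) For all $r<\infty$ and $\eta>0$ there is a constant $C$ such that, for all $N$,*
$$\big\|O(\Phi^N)-\mathbb E\,O(\Phi^N)\big\|_{L^r(\Omega)}\le CN^{-1+\eta}.$$

*(iii) For $p,r<\infty$ and $f\in C_c^\infty(\mathbb R^2)$, the moment $\mathbb E\|\Phi_t^N(f)\|_p^r$ is bounded uniformly in $t\ge1$, in $N$, in $L_N\le e^N$ and in the initial remainder.*

***Proof –*** *Step 1: Moments.* By Lemma 4 applied to $f/\rho$, we have
$$\|Z_t(f)\|_\infty\le C_fA,\qquad\|Z_t(f)-Z_{j,t}(f)\|_\infty\le C_f\,\mathsf d(\widehat Z,\widehat Z_j).$$
Together with (4.2), the first bound gives
$$\|\Phi_t(f)\|_p\le C_f\Big(\frac{CAp}{t\wedge1}\Big)^b, \tag{5.1}$$
and the same bound holds for every $\Phi_j$. By (3.5) and Hölder's inequality, the variables $O(\Phi^N)$ and $O(\Phi_j^N)$ are bounded in every $L^r(\Omega)$, uniformly in $N$ and $j$.

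For (iii), apply (5.1) on the time interval $[t-1,t]$. This bound does not involve the value of $Y$ at time $t-1$. By stationarity, the law of the constant $A$ attached to this interval does not depend on $t$.

*Step 2: Convergence in probability.* In the product that defines $O$, replace the factors one at a time. We estimate the difference in $L^2$ by (4.8), and the other factors in $L^{2k}$ by (5.1). This gives
$$|O(\Phi)-O(\Phi_j)|\le C2^{-j/20}$$
in setting (F), and also in setting (M) on the event $\{A\le A_0\}$, with $C$ independent of $N$. Proposition 3 and (3.5) then show that $O(\Phi^N)\to O(\Phi^\infty)$ in probability. By Step 1 the convergence holds in every $L^r(\Omega)$.

*Step 3: Concentration.* Fix $j$ and $N$. The process $Z_j$ is a Gaussian variable in the space of continuous paths $z$ of Hermitian trigonometric polynomials with frequencies $|k|\le2^j$. The unit ball $\mathcal K$ of its Cameron–Martin space consists of the paths
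$$\zeta_t=\sqrt{2\lambda}\int_{-\infty}^te^{(t-s)(\Delta-1)}\Pi_jh_s\,ds,\qquad\int_{\mathbb R\times\mathbb T_L^2}\tau(h^2)\le N^{-2}.$$
Each path $z$ defines a regular noise $\widehat z$ through (1.4), hence a remainder $Y(z)$ and an observable $\mathsf O(z):=O(z+Y(z))$. Let $\mathcal G$ be the set of paths for which $\widehat z$ has size at most $A_0$. By (3.5), $\mathbb P(Z_j\notin\mathcal G)\le e^{-N}$.

Let $0<\eta<1$. Suppose that $z$ and $z+\zeta$ belong to $\mathcal G$, with $\zeta\in N^\eta\mathcal K$. By (1.2), the function $Y(z+\zeta)+\zeta$ is a solution with data
$$\big(\widehat z,\ y^N+\zeta_0,\ \sqrt{2\lambda}\,\Pi_jh\big).$$
The periodization of $\rho$ is bounded uniformly in $L\ge1$. So both $\|\zeta_0\|_2$ and the norm of the forcing are at most $CN^{-1+\eta}$. For large $N$, Proposition 8 bounds the $\mathbb L^2$ distance between the two fields $z+\zeta+Y(z+\zeta)$ and $z+Y(z)$. Both fields satisfy (5.1) with $A=A_0$. As in Step 2 we conclude that
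$$|\mathsf O(z+\zeta)-\mathsf O(z)|\le CN^{-(1-\eta)^2}\le CN^{-1+2\eta}, \tag{5.2}$$
with $C$ independent of $j$ and $N$.

Let $\mu$ be a median of $\mathrm{Re}\,\mathsf O(Z_j)$. The set $B=\mathcal G\cap\{\mathrm{Re}\,\mathsf O\le\mu\}$ has probability at least $\frac12-e^{-N}\ge\frac18$. By the Gaussian isoperimetric inequality [Bo], $Z_j$ belongs to $B+s\mathcal K$ outside an event of probability at most $Ce^{-s^2/4}$.

Take $s=N^\eta$ and use (5.2). Arguing in the same way with the opposite inequality, we get
$$\mathbb P\big(|\mathrm{Re}\,\mathsf O(Z_j)-\mu|>CN^{-1+2\eta}\big)\le Ce^{-N^{2\eta}/4}+2e^{-N}.$$
The imaginary part is treated likewise. With the moment bounds of Step 1, this gives (ii) for $O(\Phi_j^N)$, uniformly in $j$, after renaming $\eta$.

For fixed $N$, the variable $O(\Phi_j^N)$ converges to $O(\Phi^N)$ in every $L^r(\Omega)$ as $j\to\infty$, by (4.8) and (5.1). So (ii) follows. Finally, (ii) with a large $r$ and the Borel–Cantelli lemma upgrade Step 2 to almost sure convergence. ▶

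## A – Enhancing the matrix and $q$-Gaussian noises

We prove Theorem 6. Constants may now depend on $\lambda$, $m$ and $q$, and in setting (M) also on $T$. For a finitely supported real tensor $f$, set
$$\begin{aligned}I_1(f)&:=\sum f_k\,\xi_k,\\ I_2(f)&:=\sum f_{kl}\,(\xi_k\xi_l-\delta_{kl}),\\ I_2^\sharp(f)\,u&:=\sum f_{kl}\,(\xi_ku\xi_l-\delta_{kl}\Gamma u),\\ I_3(f)&:=\sum f_{kln}\,(\xi_k\xi_l\xi_n-\delta_{kl}\xi_n-\delta_{ln}\xi_k-\delta_{kn}\Gamma\xi_l).\end{aligned}$$
We write $I(f)$ for any of these four objects and $d\le3$ for its degree. We write $\|I(f)\|$ for its norm as an operator on $L^2(\mathcal M)$, where elements of $\mathcal M$ act by left multiplication.

The following estimates are of a known type. The moment comparison used for matrices goes back to Haagerup & Thorbjørnsen [HT]; see also Pisier [Pi].

**12 – Lemma.** *Let $\|f\|$ be the Hilbert norm of $f$. In settings (Q) and (F) one has $\|I(f)\|\le C\|f\|$. In setting (M),*
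$$\big\|\,\|I(f)\|\,\big\|_{L^r(\Omega)}\le C(r/N)^{3/2}\|f\|\qquad(r\ge N).$$
*In particular the maps $I$ extend to all Hilbert tensors.*

***Proof –*** *Setting (M).* We have $\mathbb E[\xi_ku\xi_l]=\delta_{kl}\tau(u)1$, so the entries of $I(f)$ are ordinary Wick products. Let $G^{(1)},\dots,G^{(d)}$ be independent copies of the family $(\xi_k)$, and realize $\xi$ as $d^{-1/2}\sum_lG^{(l)}$. Define
$$X_f:=\sum f_{k_1\dots k_d}\,G^{(1)}_{k_1}\cdots G^{(d)}_{k_d}.$$
In the case of $I_2^\sharp$, take instead the operator $X_f:u\mapsto\sum f_{kl}\,G_k^{(1)}uG_l^{(2)}$. Then $I(f)=d^{d/2}\,\mathbb E[X_f\mid\xi]$. By Jensen's inequality it suffices to bound $X_f$.

Wick's formula gives
$$\mathbb E\,\mathrm{Tr}(X_fX_f^*)^n=\sum_\pi w(\pi)\,f_\pi,$$
where $\pi$ runs over the pairings of letters that carry the same superscript. The weights $w(\pi)$ do not depend on $f$. They are nonnegative, because the covariances of the GUE entries are nonnegative.

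The number $f_\pi$ is a full contraction of $2n$ copies of $f$. No copy is contracted with itself, since its $d$ letters carry different superscripts. Repeated use of the Cauchy–Schwarz inequality therefore gives $|f_\pi|\le\|f\|^{2n}$. For $f=e_1^{\otimes d}$ every $f_\pi$ equals $1$. Comparing with this case, we find
$$\mathbb E\|X_f\|^{2n}\le\|f\|^{2n}\,N^2\,\big(\mathbb E\|\xi_1\|_\infty^{2n}\big)^d.$$
The norm of a GUE matrix has $L^r(\Omega)$ norm at most $C\sqrt{r/N}$ for $r\ge N$. Choosing $2n\in[r,r+2]$ gives the claim.

*Setting (F).* By the matrix bound, $\|I^N(f)\|\le C\|f\|$ with probability at least $1-e^{-N}$. Let $u$ be a polynomial in finitely many $y(x)$ and $\xi_k$, and let $u^N$ be the same polynomial in the matrices. By asymptotic freeness, the inequality $\|I^N(f)u^N\|_2\le C\|f\|\|u^N\|_2$ passes to the limit. Such elements $u$ are dense in $L^2(\mathcal M)$.

*Setting (Q).* The objects $I_1,I_2,I_3$ are the $q$-Wick products, and the bound $\|I_d(f)\|_\infty\le C_{q,d}\|f\|$ is Bożejko's inequality [Boz].

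For $I_2^\sharp$, write $\ell_k$ and $r_k$ for the left and right creation operators of $e_k$. Left and right multiplication by $\xi_k$ are $\ell_k+\ell_k^*$ and $r_k+r_k^*$, and one has $\ell_k^*r_l=r_l\ell_k^*+\delta_{kl}\Gamma$. Hence
$$I_2^\sharp(f)=\sum f_{kl}\big(\ell_kr_l+\ell_kr_l^*+r_l\ell_k^*+\ell_k^*r_l^*\big).$$
Bożejko & Speicher [BoS] proved that, for any vectors $v_k$ of the Fock space,
$$\Big\|\sum_k\ell_kv_k\Big\|^2\le\frac1{1-|q|}\sum_k\|v_k\|^2.$$
By symmetry the same holds for the $r_k$. In particular, $\sum_lf_{kl}r_l$ and its adjoint have norm at most $C(\sum_lf_{kl}^2)^{1/2}$. So the first two sums have norm at most $C\|f\|$. The last two sums are their adjoints, because $\ell_k$ and $r_l$ commute. ▶

***Proof of Theorem 6 –*** *Step 1: Kernels.* Set $\widehat z_j=\widehat Z_j-\widehat Z_{j-1}$, with $\widehat Z_{-1}=0$ and $g_{-1}=0$. The frequencies of $\widehat z_j$ are at most $3\cdot2^j$, so $\Delta_i\widehat z_j=0$ for $i>j+2$.

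Apart from the constant $m$ in $\widehat z_0$, each component of $\Delta_i\widehat z_j(t,x)$ is a fixed linear combination of objects $I(f)$, or of left and right multiplications by them, with
$$f=f(t,x)=\Delta_i\big(g_j^{\otimes d}-g_{j-1}^{\otimes d}\big)(t,x).$$
By (2.3),
$$\|f\|^2=\lambda^d\int\varphi_i(k_1+\dots+k_d)^2\prod_l\frac{\sigma_L(dk_l)}{1+|k_l|^2}.$$
The integral is over $2^{j-1}<\max_l|k_l|\le2^j$, without the lower constraint if $j=0$.

A ball of radius $R\ge1$ has $\sigma_L$-measure at most $CR^2$, uniformly in $L\ge1$. So integrating the largest frequency gives a factor $C4^{i-j}$, and each other frequency gives a factor $C(1+j)$. Thus
$$\|f(t,x)\|\le C(1+j)\,2^{i-j}. \tag{A.1}$$
Formula (2.3) also gives $\|g_j(z)-g_j(z')\|\le C2^j|z-z'|^{1/2}$ for spacetime points with $|z-z'|\le1$. Therefore
$$\|f(z)-f(z')\|\le C(1+j)\,2^{i-j}\cdot4^j|z-z'|^{1/2}. \tag{A.2}$$

*Step 2: Bounds on $L^2(\mathcal M)$.* Define
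$$A_*:=1+\sum_{j\ge0}\ \sum_{i\le j+2}(1+j)^{-6}\,2^{j-i}\,[\Delta_i\widehat z_j]_2.$$
In settings (Q) and (F), Lemma 12 and (A.1) give $A_*\le C$.

In setting (M), cover $[0,T]\times\mathbb T_L^2$ by $CL^216^{3j}$ cubes of side $16^{-j}$. Given $r\ge N$, set $r_j=r+12+j$. Use Lemma 12, (A.1), (A.2) and Kolmogorov's criterion on each cube, rescaled to unit size. They bound the $L^{r_j}(\Omega)$ norm of the supremum over that cube by $C(r_j/N)^{3/2}(1+j)2^{i-j}$.

Since $\log L\le N$, the number of cubes raised to the power $1/r_j$ is bounded. Hence
$$\big\|[\Delta_i\widehat z_j]_2\big\|_{L^r(\Omega)}\le C(r/N)^{3/2}(1+j)^{5/2}\,2^{i-j}.$$
Summing over $i$ and $j$ gives $\|A_*\|_{L^r(\Omega)}\le C(r/N)^{3/2}$.

In all three settings we now have
$$[\Delta_i\widehat z_j]_2\le A_*(1+j)^6\,2^{i-j}. \tag{A.3}$$
Consequently, for $j'\ge j$,
$$\mathsf d(\widehat Z_j,\widehat Z_{j'})\le CA_*\sum_{n>j}(1+n)^6\,2^{-n/6}\le CA_*2^{-j/7}.$$

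*Step 3: Interpolation.* Summing (A.3) gives $\|Z_j\|_\infty\le CA_*(1+j)^7$. By (1.4), the operators $W_j$ and $\Delta_iW_j$ therefore have norm at most $CA_*^2(1+j)^{14}$ on $\mathcal M$. The Riesz–Thorin theorem, applied between this bound and (A.3), gives
$$[\Delta_i\widehat z_j]_p\le CA_*^2(1+j)^{14}\,2^{-2(j-i)/p}\qquad(i\le j+2,\ 2\le p<\infty).$$
The sum of the right-hand side over $j\ge i-2$ is at most $CA_*^2\,p\,(p+i)^{14}$. So every $\widehat Z_j$ has size at most $A:=CA_*^2$, and this number has the announced properties. ▶
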